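\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bz}{\mathbf z}
\newcommand{\bx}{\mathbf x}
\newcommand{\bt}{\mathbf t}
\newcommand{\bs}{\mathbf s}
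\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bn}{{\boldsymbol\nu}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}

\title{Lattice Orbifolds By Reductive Groups\\ And Their Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the fixed points of the vertex operator algebra of a positive
definite even lattice under an arbitrary reductive group of automorphisms. We
list all irreducible modules, unitary or not, and we describe the whole module
category by equivariant sheaves on nilpotent cones. For finite groups of lifted
isometries the list is the one found by Dong and Xu. The main step holds for
every simple vertex operator algebra: each irreducible module of an orbifold by
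a reductive group occurs in a twisted module. 2020MSC: 17B69, 81R10.
\end{abstract}

\section{Introduction}

Let $Q$ be a positive definite even lattice, with conformal net $\mathcal A_Q$
and vertex operator algebra (VOA) $V_Q$. Let $\Gamma$ be a finite group of lifts
of isometries of $Q$. Our point of departure is the main theorem of Dong and Xu
\cite{DX}. It labels the irreducible representations of $\mathcal A_Q^\Gamma$ by
an element $\sigma\in\Gamma$, a $\sigma$-twisted sector taken from a set with
$|(Q^*/Q)^\sigma|$ elements, and a projective representation of the stabilizer
of that sector. These representations generate a unitary modular tensor
category. The theorem can be read equally as a statement on $V_Q^\Gamma$, since
this VOA is strongly rational \cite{Rs} and has the same representation category
as its net (cf. \cite{CKLW}, \cite{OA}). We ask what becomes of the
classification when the group is infinite and the representations need not be
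unitary. Without unitarity the question belongs to the VOA, and the natural
groups are all reductive subgroups $G\subset\Aut V_Q$. This includes all compact
groups, because a compact group and its complexification have the same fixed
points.

For finite groups much is known. The description of an orbifold by twisted
sectors is due to M\"uger \cite{Mu} for completely rational nets, and to
Mar\'in-Salvador \cite{Ma} for all conformal nets. For VOAs it was proved in
\cite{DRX} and \cite{Mc2} under assumptions on the orbifold, and Riesen
\cite{Rs} has verified these when the VOA is simple, $C_2$-cofinite and of CFT
type. For lifts of $-1$ the tensor category is computed in \cite{GLM}. For
compact groups, \cite{DLM} and \cite{Mc1} treat the modules that occur in the VOA
itself. Beyond these there are classifications in special cases, such as
\cite{DN2}, and physical arguments for continuous orbifolds \cite{GS}. We know
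of no earlier classification of all modules for a general infinite group. The
difficulty is that such an orbifold has a continuum of irreducible modules, which
in general are not $C_1$-cofinite. So one can neither count them, as in
\cite{DX}, nor induce them inside a known tensor category.

Our main result is Th.~\ref{main}. Let $g\in G$ be semisimple. There are
$|(Q^*/Q)^g|$ irreducible $g$-twisted $V_Q$-modules $W$. The stabilizer $G_W$ of
$W$ acts projectively on $W$, and we have
\[
W=\bigoplus_\delta\ \delta^*\otimes M(g,W,\delta),
\]
where $\delta$ runs over the irreducible projective representations of $G_W$ with
the appropriate cocycle. We show that the $M(g,W,\delta)$, with the triples taken
up to conjugacy, are exactly the irreducible $V_Q^G$-modules. We also determine
all the other modules, including those on which $L_0$ has Jordan blocks. Those
belonging to $(g,W)$ form a category equivalent to a category of projectively
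$G_W$-equivariant sheaves on the Lie algebra of $G_W$, supported on its nilpotent
cone. When $G$ is finite this Lie algebra is zero, and the list of \cite{DX} is
what remains.

The proof has two steps. The first, Th.~\ref{ind}, needs no rationality,
cofiniteness or unitarity: for any simple VOA $V$ and reductive $G$, every
$V^G$-module is the space of invariants of an equivariant twisted $V$-module. A
$V^G$-module gives correlation functions of the fields of $V$, but only as formal
series near the point where all insertions coincide. Using
$\bigwedge^{d+1}\C^d=0$ we show that these series satisfy differential equations
with constant coefficients (cf. Prop.~\ref{key}). Hence they can be expanded
again at the origin. In the second step we take $V=V_Q$ and combine Luna's slice
theorem, Li's $\Delta$-operator and the classification in \cite{BK}.

Some ideas come from elsewhere. Modules with multivalued fields and no prescribed
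twist were studied, for finite monodromy, by Tanabe \cite{T}.
Prop.~\ref{monodromy} is an algebraic form of the grading in \cite{Mu}. In
Prop.~\ref{key}, the determinant is suggested by the construction of conjugate
sectors by Doplicher, Haag and Roberts, and the removal of unwanted terms by
directional derivatives is the device used in the Darmois--Skitovich theorem.
That representations should form families over $G$-connections is the point of
view of \cite{CDGG} and \cite{FL}.

Our modules have finite dimensional weight spaces. Some restriction is necessary,
but we have not found the weakest one (cf. Remark~\ref{sharp}). We make no claim
about tensor products when $G$ is infinite.

In \S2 we introduce twisted modules and their monodromy. \S3 contains the
induction theorem and its consequence, Cor.~\ref{occurs}. Lattices are treated in
\S4, and Th.~\ref{main} is proved in \S\ref{last}.

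\section{Preliminaries}

\subsection{Modules and orbifolds}

Let $V=\bigoplus_{h\ge -h_0}V_h$, $h_0\geq0$, be a simple VOA over $\C$, with
$Y(a,z)=\sum_n a_{(n)}z^{-n-1}$. A \emph{weak module} is not required to have a
grading. By a \emph{module} we mean a weak module $M$ which is the direct sum of
finite dimensional generalized eigenspaces $M_\mu$ of $L_0$, such that for each
$\mu$ we have $M_{\mu-n}=0$ for all large integers $n$.

Let $G$ be a reductive complex algebraic group, not necessarily connected, acting
faithfully and rationally on $V$ by automorphisms. Put $B=V^G$. In any rational
representation of $G$, we write $E$ for the equivariant projection onto the
invariants. By \cite{DLM}, applied to a maximal compact subgroup, every
irreducible rational representation of $G$ occurs in $V$.

A \emph{tensor} is an element $\alpha$ of some $V_{h_1}\otimes\dots\otimes V_{h_r}$,
and the factors are its \emph{legs}. Define $Y(\alpha,\bz)$ by linearity from
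$Y(a_1,z_1)\cdots Y(a_r,z_r)$, and set
\[
\kappa_\alpha(\bz)=\prod_{i<j}(z_i-z_j)^{2(h_i+h_j+2h_0)},\qquad
[\alpha](\bx)=\kappa_\alpha(\bx)Y(\alpha,\bx)\one .
\]
The exponents are even and at least the orders of locality. So
$[\alpha]\in V[[\bx]]$, and $[\alpha]$ is unchanged when legs and variables are
permuted together. Also $E[\alpha]=[E\alpha]$. We write
$\kappa_{\alpha\otimes\beta}=\kappa_\alpha\kappa_\beta\kappa_{\alpha,\beta}$.

\subsection{Twisted modules}

For a vector space $W$, let $W\{\bz\}$ consist of the finite sums of series
$\bz^\rho(\log\bz)^kf(\bz)$, where $\rho\in\C^r$, $k\in\Z_{\geq0}^r$ and
$f\in W[[\bz]]$. Substituting $z_i=z+x_i$ gives a map
$W\{\bz\}\to W\{z\}[[\bx]]$, the \emph{diagonal expansion}.

This map is injective. Indeed, put $x_i=z(e^{t_i}-1)$. The coefficient of
$z^s(\log z)^0$ is then a finite sum $\sum c_{\rho,k}\bt^ke^{\rho\cdot\bt}$ over
$\rho_1+\dots+\rho_r=s$, where the $c_{\rho,k}$ are the coefficients of the
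original series. The series $\bt^ke^{\rho\cdot\bt}$ are linearly independent.

\begin{definition}\label{multi}
A \emph{multivalued module} is a space $W$ with a linear map
$a\mapsto Y_W(a,z)\in\Hom(W,W\{z\})$ such that $Y_W(\one,z)=1$ and, for every
tensor $\alpha$ and $w\in W$, the series $\kappa_\alpha(\bz)Y_W(\alpha,\bz)w$ lies
in $W\{\bz\}$ and has diagonal expansion $Y_W([\alpha](\bx),z)w$.

Put $Y_W'(a,z)=Y_W(a,e^{2\pi i}z)$, that is, replace $z^\rho$ by
$e^{2\pi i\rho}z^\rho$ and $\log z$ by $\log z+2\pi i$. For $g\in\Aut V$, we call
$W$ \emph{$g$-twisted} if $Y_W'(a,z)=Y_W(ga,z)$ for all $a$. We call $W$
\emph{$G$-twisted} if $Y'_W(b,z)=Y_W(b,z)$ for all $b\in B$. A $G$-twisted module
is \emph{equivariant} if it carries a rational action of $G$ with
$kY_W(a,z)k^{-1}=Y_W(ka,z)$ for $k\in G$.
\end{definition}

No grading is assumed in this definition. The axiom for two legs amounts to
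locality together with the product formula
\begin{equation}\label{prod}
\big((z_1-z)^NY_W(a,z_1)Y_W(b,z)w\big)\big|_{z_1=z+\xi}
=\xi^NY_W(Y(a,\xi)b,z)w\qquad(N\gg0),
\end{equation}
and these two properties give the general case by induction on the number of
legs. Thus $g$-twisted modules are those of \cite{B}. For $g$ of finite order they
are the usual weak twisted modules (cf. \cite{L1}). A $G$-twisted module is a weak
$B$-module. Note that $Y'_W$ is again a multivalued module structure, and that it
is local with respect to $Y_W$. For $W=V$ the axiom gives
\begin{equation}\label{cluster}
[\alpha\otimes\beta](\xi+\bx,\bx')=
\kappa_{\alpha,\beta}(\xi+\bx,\bx')\,Y([\alpha](\bx),\xi)\,[\beta](\bx').
\end{equation}

\begin{lemma}\label{basic}
Let $W$ be a multivalued module.

(1) The submodule generated by $w\in W$ is spanned by the coefficients of
$Y_W(a,z)w$, $a\in V$.

(2) If $p_1,\dots,p_d\in V$ are linearly independent and $\sum_lY_W(p_l,z)w_l=0$,
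then all $w_l=0$.

(3) If $p_1,\dots,p_d$ is a basis of a $G$-submodule $A\subset V_h$, there are
finitely many invariant tensors $\beta^\nu=\sum_kp_k\otimes q_k^\nu\in A\otimes V_\nu$
with
\begin{equation}\label{dual}
\sum_\nu (q_k^\nu)_{(\nu+h-1)}p_l=\delta_{kl}\one .
\end{equation}
\end{lemma}

\begin{proof}
(1) Modulo the stated span, $\kappa_\alpha Y_W(\alpha,\bz)w$ has zero diagonal
expansion. So it vanishes, and $\kappa_\alpha$ can be cancelled in iterated
series.

(2) Since $V$ is simple, $(p_1,\dots,p_d)$ generates the module $V^{\oplus d}$ by
the density theorem. By (1), for each $k$ there is a finite sum $T_k$ of modes
$u_{(n)}$ with $T_kp_l=\delta_{kl}\one$. By \eqref{prod}, the hypothesis implies
$\sum_lY_W(u_{(n)}p_l,z)w_l=0$ for all $u$ and $n$. Hence $w_k=0$.

(3) Keep only the terms of $T_k$ which map $V_h$ to $V_0$. This gives tensors
$\beta^\nu$ satisfying \eqref{dual}. That equation says that the image of
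$(\beta^\nu)_\nu$ under an equivariant linear map to $\Hom(A,A\otimes V)$ is the
invariant element $a\mapsto a\otimes\one$. So we may replace $\beta^\nu$ by
$E\beta^\nu$.
\end{proof}

\subsection{Monodromy and invariants}

Let $\cO(G)$ be the algebra of regular functions on $G$.

\begin{proposition}\label{monodromy}
For each $G$-twisted module $W$ there is a unique linear map
$P:\cO(G)\to\End_V(W)$ such that
\begin{equation}\label{P}
Y_W'(a,z)=\sum_jY_W(a_j,z)P(f_j)\quad\text{whenever}\quad ga=\sum_jf_j(g)a_j
\ \text{ for all } g\in G.
\end{equation}
It is an algebra homomorphism, and it commutes with all module maps. If $W$ is
equivariant, then $P$ is equivariant for the conjugation action of $G$ on itself.
\end{proposition}

\begin{proof}
We drop the subscript $W$. Let $(\sigma_{kl})$ be an irreducible matrix
representation of $G$. Choose $p$, $q^\nu$ as in Lemma~\ref{basic}(3) with
$gp_l=\sum_k\sigma_{kl}(g)p_k$. Let $\tilde p$ be any family in a weight space
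which transforms by the same matrices.

The tensor $\beta=\sum_k\tilde p_k\otimes q_k^\nu$ is invariant, so $[\beta]$ has
coefficients in $B$. Hence $\kappa_\beta Y(\beta,z,u)$ and
$\kappa_\beta Y'(\beta,z,u)$ have the same diagonal expansion, and are equal. We
may cancel $\kappa_\beta$, since $z-u$ is invertible on series in $u$ with
coefficients in $W\{z\}$. Therefore, for $w\in W$ and large $N$,
\[
\sum_kY(\tilde p_k,z)\big((u-v)^NY(q_k^\nu,u)Y'(p_l,v)w\big)
=\sum_kY'(\tilde p_k,z)\big((u-v)^NY'(q_k^\nu,u)Y'(p_l,v)w\big).
\]
Both brackets lie in $W\{u,v\}$. Put $u=v+\xi$, take the coefficient of
$\xi^{N-\nu-h}v^0$, and sum over $\nu$. By \eqref{prod} and \eqref{dual} the right
side becomes $Y'(\tilde p_l,z)w$. So there are vectors $w_{kl}$, independent of
$\tilde p$, with
\[
Y'(\tilde p_l,z)w=\sum_kY(\tilde p_k,z)w_{kl}.
\]
They are unique by Lemma~\ref{basic}(2). The $\sigma_{kl}$ form a basis of
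$\cO(G)$ as $\sigma$ varies, so $P(\sigma_{kl})w=w_{kl}$ defines the unique linear
map $P$ satisfying \eqref{P}. Uniqueness implies that $P$ commutes with module
maps and is equivariant.

Since $Y(a,u)$ is local with respect to both $Y(p_k,z)$ and $Y'(p_l,z)$,
\[
(z-u)^N\sum_kY(p_k,z)\,[P(\sigma_{kl}),Y(a,u)]\,w=0 .
\]
Cancelling $(z-u)^N$ and using Lemma~\ref{basic}(2), we get $P(f)\in\End_V(W)$.

Finally, let $a,b$ be homogeneous, and write $ga=\sum f_j(g)a_j$ and
$gb=\sum f'_k(g)b_k$ in bases of their weight spaces. Compute $Y'(a_{(n)}b,z)$ by
\eqref{P} and by \eqref{prod}. This shows
$\sum_{j,k}Y((a_j)_{(n)}b_k,z)C_{jk}=0$ for all $n$, where
$C_{jk}=P(f_jf'_k)-P(f_j)P(f'_k)$. By injectivity of the diagonal expansion,
$\sum_{j,k} Y(a_j,z)Y(b_k,u)C_{jk}=0$. Two applications of Lemma~\ref{basic}(2)
give $C_{jk}=0$. Such functions $f_j$ span $\cO(G)$, and $P(1)=1$. So $P$ is a
homomorphism.
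\end{proof}

We call $P$ the \emph{monodromy} of $W$. For $g\in G$, the module $W$ is
$g$-twisted exactly when $P$ is evaluation at $g$.

\begin{proposition}\label{ff}
An equivariant module $W$ is generated by $W^G$. The functor $W\mapsto W^G$, from
equivariant modules to weak $B$-modules, is exact and fully faithful. It gives a
bijection between the $G$-stable submodules of $W$ and the $B$-submodules of
$W^G$.
\end{proposition}

\begin{proof}
Exactness holds since $G$ is reductive. Suppose $W\neq0$, and let $w_1,\dots,w_d$
be a basis of an irreducible $G$-submodule of $W$. The dual representation occurs
in $V$, so $\sum_lp_l\otimes w_l$ is invariant for some linearly independent
$p_l$. Then $\sum_lY_W(p_l,z)w_l$ has invariant coefficients, and it is nonzero by
Lemma~\ref{basic}(2). Thus $W\ne0$ implies $W^G\neq0$. Applying this to the
quotient by the submodule generated by $W^G$ proves the first statement.

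If $M\subset W^G$ is a $B$-submodule, the submodule generated by $M$ has
invariants $M$. This follows from Lemma~\ref{basic}(1) and
$E(Y_W(a,z)m)=Y_W(Ea,z)m$. So we have the bijection, and faithfulness is clear.

Let $f:W_1^G\to W_2^G$ be $B$-linear. Its graph generates a submodule of
$W_1\oplus W_2$, whose projection to $W_1$ is bijective on invariants and hence
bijective. This submodule is the graph of an extension of $f$.
\end{proof}

\section{Correlation functions and induced modules}

In this section $M=\bigoplus_{n\geq0}M(n)$ is a $B$-module, where
$M(n)=M_{\mu+n}$ for a fixed $\mu$. Every $B$-module is a direct sum of such
modules.

\subsection{Correlation functions}

\begin{lemma}\label{two}
Let $\alpha,\beta$ be invariant tensors and let $m\in M$. The series
\[
\kappa_{\alpha,\beta}(z+\bx,z'+\bx')\,Y_M([\alpha](\bx),z)\,Y_M([\beta](\bx'),z')\,m
\]
is unchanged if the two vertex operators are interchanged. It lies in
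$M((z,z'))[[\bx,\bx']]$, and at $z'=z$ it equals
$Y_M([\alpha\otimes\beta](\bx,\bx'),z)m$.
\end{lemma}

\begin{proof}
The coefficient of a monomial in $\bx,\bx'$ is a finite sum
\[
\sum_j(z-z')^{n_j}Y_M(b_j,z)Y_M(b_j',z')m,\qquad n_j\geq0,\quad b_j,b_j'\in B.
\]
By \eqref{cluster}, $\sum_j\xi^{n_j}Y(b_j,\xi)b_j'$ is the same coefficient of
$[\alpha\otimes\beta](\xi+\bx,\bx')$, so it has no pole in $\xi$. By the Jacobi
identity the corresponding sum of commutators vanishes. This gives the first two
claims. For the last, apply \eqref{prod} to each term, cancel $\xi^N$, and put
$\xi=0$.
\end{proof}

For an invariant tensor $\alpha$ with legs of weights $h_i$, put
$e(\alpha)=\deg\kappa_\alpha-\sum h_i$. The coefficient of a monomial of degree
$j$ in $[\alpha]$ has weight $j-e(\alpha)$. So there are series
$\alpha^{n'n}(\bt)\in\Hom(M(n),M(n'))[[\bt]]$ with
\begin{equation}\label{corr}
Y_M([\alpha](\bx),z)m\,\big|_{x_i=z(e^{t_i}-1)}
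=\sum_{n'}z^{n'-n+e(\alpha)}\alpha^{n'n}(\bt)m,\qquad m\in M(n).
\end{equation}
Since $\sum_i\partial_{x_i}[\alpha]=L_{-1}[\alpha]$, the operators $z\partial_z$
and $\sum_i\partial_{t_i}$ agree on the left side. Hence
\begin{equation}\label{hom}
\sum_i\partial_{t_i}\alpha^{n'n}=(n'-n+e(\alpha))\,\alpha^{n'n}.
\end{equation}

\begin{lemma}\label{split}
Let $\alpha,\beta$ be invariant tensors, with variables $\bt$ and $\bs$. Let
$\kappa_j$ be the part of $\kappa_{\alpha,\beta}$ of degree $j$ in the variables of
$\beta$. Then $(\alpha\otimes\beta)^{n'n}$ is a finite sum $\sum_{l\geq0}R_l$,
where
\[
R_l=\sum_{k=0}^l\kappa_{l-k}(e^\bt,e^\bs)\,\alpha^{n'k}(\bt)\,\beta^{kn}(\bs),
\qquad \sum_i\partial_{s_i}R_l=(l-n+e(\beta))R_l .
\]
\end{lemma}

\begin{proof}
In Lemma~\ref{two} take $m\in M(n)$, put $x_i=z(e^{t_i}-1)$ and
$x_i'=z'(e^{s_i}-1)$, and project to $M(n')$. The result is homogeneous in
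$(z,z')$, and the term containing $z'^{\,l-n+e(\beta)}$ has coefficient $R_lm$.
The opposite order of the vertex operators shows that the power of $z$ is at
least $e(\alpha)-n$. So $R_l=0$ for large $l$. Now put $z'=z$. The eigenvalue is
given by \eqref{hom}.
\end{proof}

\subsection{Differential equations}

We single out one leg, numbered $0$, and write $\partial=\partial_{t_0}$. For a
nonzero polynomial $\chi$, let $\cE(\chi)$ be the space of power series
annihilated by
\[
\chi^{[L]}(\partial):=\chi(\partial)\chi(\partial-1)\cdots\chi(\partial-L)
\]
for some $L$. Each element of $\cE(\chi)$ is a finite sum of terms
$t_0^ke^{\rho t_0}f$, where $f$ does not involve $t_0$, $k<\deg\chi$, and $\rho$ is
a root of $\chi$ plus a nonnegative integer. The following facts are immediate.
\begin{itemize}
\item $\cE(\chi)$ is stable under derivatives, and under multiplication by
$e^{t_0}$ and by series in the other variables.
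\item $e^{-ct_0}\cE(\chi)=\cE(\chi(\cdot+c))$ and
$\cE(\chi)+\cE(\chi')\subset\cE(\chi\chi')$.
\item If $\chi^{[L]}(\partial)F\in\cE(\chi')$, then $F\in\cE(\chi\chi')$.
\end{itemize}

\begin{proposition}\label{key}
For all $h$ and $n$ there is a nonzero polynomial $\chi$ such that
$\alpha^{n'n}\in\cE(\chi)$ for every $n'$ and every invariant tensor $\alpha$ whose
leg $0$ has weight $h$. Here $\chi$ does not depend on the number or on the weights
of the other legs.
\end{proposition}

\begin{proof}
We use induction on $n$, for all $h$ at once. Let $d=\dim V_h>0$, and choose
$\beta^\nu=\sum_k p_k\otimes q_k^\nu$ as in Lemma~\ref{basic}(3) for $A=V_h$.

\smallskip\noindent\emph{Step 1: a determinant.}
For $\bn=(\nu_1,\dots,\nu_d)$, place $\beta^{\nu_j}$ in legs $(j,j')$, $1\le j\le d$,
with the $p$ factor in leg $j$. Put
\[
D_\bn=\sum_{\pi\in S_d}\sgn(\pi)\,\pi(\beta^{\nu_1}\otimes\dots\otimes\beta^{\nu_d}),
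\]
where $\pi$ permutes the legs $1,\dots,d$. These are finitely many invariant
tensors. We claim that $\one$ lies in the span of the coefficients of the series
$[D_\bn]$.

In $\kappa_{D_\bn}^{-1}[D_\bn]$, put $x_{j'}=x_j+\xi$ and take the coefficient of
$\xi^{-\nu_j-h}$. By \eqref{prod} this replaces the legs $j'$ and $j$ by their
$(\nu_j+h-1)$-th product, and the coefficients stay in the span. Do this for each
$j$ and sum over $\bn$. By \eqref{dual} the result is
\[
\sum_\pi\sgn(\pi)\sum_{k_1,\dots,k_d}\prod_j\delta_{k_j,k_{\pi(j)}}\ \one=d!\,\one .
\]
This proves the claim. By \eqref{corr}, there are therefore finite linear
combinations $\ell_\bn$ of Taylor coefficients such that
\begin{equation}\label{ell}
\sum_\bn\ell_\bn(D_\bn^{nn})=1\quad\text{in }\End M(n).
\end{equation}

\smallskip\noindent\emph{Step 2: elimination.}
The legs $0,1,\dots,d$ of $\alpha\otimes\beta^{\nu_1}\otimes\dots\otimes\beta^{\nu_d}$
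all lie in $V_h$. Since $\bigwedge^{d+1}V_h=0$, antisymmetrizing in these legs
gives zero. The permutations which fix $0$ contribute $\alpha\otimes D_\bn$. Each
other term is the tensor product of some $\beta^{\nu_j}$, placed in legs $(0,j')$,
and an invariant tensor in the remaining legs.

Let $s_j$ be the variable of leg $j'$, and let $c=\min_\nu e(\beta^\nu)-n$. By
Lemma~\ref{split}, the series \eqref{corr} of such a term is a finite sum of
eigenvectors of $\partial+\partial_{s_j}$, with eigenvalues in $c+\Z_{\geq0}$. So
for $L$ large, depending on $\alpha$ and $n'$,
\[
\prod_{j=1}^d\prod_{i=0}^L(\partial+\partial_{s_j}-c-i)\ (\alpha\otimes D_\bn)^{n'n}=0 .
\]
Now apply Lemma~\ref{split} to $\alpha\otimes D_\bn$. The $R_l$ belong to distinct
eigenvalues of an operator with constant coefficients, so each of them satisfies
the same equation. We have
\[
R_n=\kappa_0\,\alpha^{n'n}D_\bn^{nn}+\sum_{k<n}\kappa_{n-k}\,\alpha^{n'k}D_\bn^{kn}.
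\]
By induction, the sum over $k<n$ lies in a space $\cE(\cdot)$ which is independent
of $\alpha$ and $n'$. (The sum is empty if $n=0$.) The factor $\kappa_0$ is a
monomial in the $e^{t_i}$, and the exponent $c_\bn$ of $e^{t_0}$ in it depends only
on $h$ and $\bn$. Dividing by $\kappa_0$, we obtain
\begin{equation}\label{ode}
\prod_{j=1}^d\prod_{i=0}^L(\partial+\partial_{s_j}+c_\bn-c-i)\
\big(\alpha^{n'n}D_\bn^{nn}\big)\in\cE(\chi_1),
\end{equation}
with $\chi_1$ independent of $\alpha$, $n'$ and $\bn$.

\smallskip\noindent\emph{Step 3: finiteness.}
The operator in \eqref{ode} is monic in $\partial$, of degree $K=d(L+1)$. Apply
$\ell_\bn$ in the variables of $D_\bn$ and sum over $\bn$. By \eqref{ell},
\[
\partial^K\alpha^{n'n}+\sum_{k<K}(\partial^k\alpha^{n'n})\,C_k\in\cE(\chi_1),
\qquad C_k\in\End M(n).
\]
Since $M(n)$ is finite dimensional, we may multiply on the right by the adjugate
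of the matrix polynomial $\partial^K+\sum_k C_k\partial^k$. It follows that
$\alpha^{n'n}$ is annihilated by a nonzero scalar polynomial in $\partial$, which
may still depend on $\alpha$ and $n'$.

\smallskip\noindent\emph{Step 4: uniformity.}
Step 3 holds for every $h$, so it applies to each leg of $D_\bn$. Choose a nonzero
polynomial $\psi$ with $\psi(\partial_{s_j})D_\bn^{nn}=0$ for all $j$ and $\bn$. For
any $\lambda$, the polynomial $\psi(-\lambda)-\psi(\partial_{s_j})$ is divisible by
$\lambda+\partial_{s_j}$. Take $\lambda=\partial+c_\bn-c-i$, and put
\[
\chi_2(\theta)=\prod_\bn\psi(c-c_\bn-\theta)^d .
\]
Then $\chi_2^{[L]}(\partial)$ acts on $\alpha^{n'n}D_\bn^{nn}$ as a multiple of the
operator in \eqref{ode}. Hence
$(\chi_2^{[L]}(\partial)\alpha^{n'n})D_\bn^{nn}\in\cE(\chi_1)$. Using \eqref{ell}
again, we get $\alpha^{n'n}\in\cE(\chi_1\chi_2)$. Neither $\chi_1$ nor $\chi_2$
depends on $\alpha$ or $n'$.
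\end{proof}

\subsection{Induction}

\begin{theorem}\label{ind}
Let $V$ be a simple VOA, and let $G$ be a reductive group acting faithfully and
rationally on $V$. Every $V^G$-module $M$ is isomorphic to $W^G$ for an equivariant
$G$-twisted module $W$. Thus $W\mapsto W^G$ is an equivalence from the category of
equivariant modules whose invariants form a module to the category of
$V^G$-modules.
\end{theorem}

\begin{proof}
By Prop.~\ref{ff} it suffices to construct $W$. We may assume that $M$ is graded as
above.

Let $\alpha$ be any tensor and $m\in M(n)$. By Prop.~\ref{key}, applied to each leg,
$(E\alpha)^{n'n}m$ is a finite combination of series $\bt^ke^{\rho\cdot\bt}$.
Replace these by $(\log\bz)^k\bz^\rho$ and sum over $n'$. By \eqref{hom}, different
$n'$ contribute different monomials. As $\chi$ is independent of $n'$, we obtain
$F(\alpha,\bz)m\in M\{\bz\}$. By \eqref{corr} and \eqref{hom}, its diagonal
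expansion is
\[
Y_M(E[\alpha](\bx),z)m ,
\]
and this property characterizes it. Put $\bar F(\alpha,\bz)=\kappa_\alpha^{-1}F(\alpha,\bz)$,
with the differences $z_i-z_j$ formally inverted, and extend $\bar F$ linearly. We
have the following properties.
\begin{enumerate}
\item[(a)] For fixed $m$, the exponents of $z_i$ in $F(\alpha,\bz)m$ lie in
$S+\Z_{\geq0}$ with $S$ finite, and the degree in $\log z_i$ is bounded. Both $S$
and the bound depend only on $m$ and on the weight of leg $i$.
\item[(b)] $\bar F(\alpha,\bz)$ depends only on $E\alpha$ and is symmetric in the
legs. A leg equal to $\one$ may be deleted.
\item[(c)] Substituting $z_i=z+x_i$ in
$\kappa_\alpha(\bz)\bar F(\gamma\otimes\alpha,\bu,\bz)m$ gives
$\bar F(\gamma\otimes[\alpha](\bx),\bu,z)m$.
\item[(d)] For homogeneous $b\in B$,
\[
F(b\otimes\gamma,z,\bu)m=\kappa_{b,\gamma}\,Y_M(b,z)F(\gamma,\bu)m
=\kappa_{b,\gamma}\,F(\gamma,\bu)Y_M(b,z)m .
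\]
\end{enumerate}
Property (a) is Prop.~\ref{key}. The identities in (b) and (c) hold for the series
$\kappa_\alpha^{-1}[\alpha]$ in place of $\bar F$, by locality and by
Definition~\ref{multi} for $V$. Clear denominators and apply
$Y_M(E(\cdot),z)m$. This gives the diagonal expansions of the required identities,
and these expansions are injective. In (d), the last two expressions have the same
diagonal expansion in $\bu$, by Lemma~\ref{two}. So they are equal, and therefore
lie in $M\{z,\bu\}$. By the same lemma their full diagonal expansion is that of the
first expression.

Let $\mathcal T$ be the free associative algebra on symbols $a(\rho,k)$, linear in
$a\in V$, where $\rho\in\C$ and $k\in\Z_{\ge0}$. Put
$a(z)=\sum a(\rho,k)z^\rho(\log z)^k$. Define $\varepsilon:\mathcal T\otimes M\to M$
by $\varepsilon(1\otimes m)=m$ and
\[
\varepsilon\big(a_1(z_1)\cdots a_r(z_r)\otimes m\big)
=\bar F(a_1\otimes\dots\otimes a_r,\bz)m ,
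\]
where $(z_i-z_j)^{-1}$ is expanded in powers of $z_j/z_i$ for $i<j$. Let $W$ be the
quotient of $\mathcal T\otimes M$ by the largest $\mathcal T$-submodule contained in
$\ker\varepsilon$, and let $Y_W(a,z)=a(z)$. An identity holds in $W$ if and only if
it holds after applying $\varepsilon\circ Y_W(\gamma,\bu)$ for all tensors $\gamma$,
including the empty one. By (b), $\varepsilon$ is $G$-invariant. So $G$ acts
rationally on $W$, compatibly with $Y_W$.

We check Definition~\ref{multi}. Let $w$ be the coefficient of a fixed monomial in
$Y_W(\beta,\bv)(1\otimes m)$. Then
$\kappa_\alpha\,\varepsilon\big(Y_W(\gamma,\bu)Y_W(\alpha,\bz)w\big)$ is the
coefficient of that monomial in
\[
(\kappa_\gamma\kappa_{\gamma,\alpha}\kappa_{\gamma,\beta})^{-1}\
(\kappa_{\alpha,\beta}\kappa_\beta)^{-1}\
F(\gamma\otimes\alpha\otimes\beta,\bu,\bz,\bv)m .
\]
The first factor contains only nonnegative powers of $\bz$ and $\bv$. By (a), only
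finitely many terms of the second factor contribute, and this finite set can be
chosen independently of $\gamma$. Using (a) for $\bz$, we conclude that
$\kappa_\alpha Y_W(\alpha,\bz)w\in W\{\bz\}$. Its diagonal expansion is the required
one by (c), and $Y_W(\one,z)=1$ by (b). By (d), $Y_W(b,z)$ has integral powers and
no logarithms for $b\in B$. Hence $W$ is an equivariant $G$-twisted module.

By (d), the maps $M\to W^G$, $m\mapsto1\otimes m$, and $\varepsilon:W\to M$ are
$B$-linear, and their composite is the identity. If $w\in W^G$ and
$\varepsilon(w)=0$, then
\[
\varepsilon(Y_W(a,z)w)=\varepsilon(Y_W(Ea,z)w)=Y_M(Ea,z)\varepsilon(w)=0 .
\]
By Lemma~\ref{basic}(1), $w$ generates a submodule of $\ker\varepsilon$, so $w=0$.
Therefore $W^G=M$.
\end{proof}

\begin{corollary}\label{occurs}
Every irreducible $V^G$-module $M$ is a submodule of an irreducible $g$-twisted
$V$-module for some $g\in G$. The conjugacy class of $g$ is determined by $M$.
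\end{corollary}

\begin{proof}
Write $M=W^G$. Any nonzero $m\in M$ generates $W$, so $W$ has an irreducible quotient
$\bar W$ in which $m\neq0$. Then $M$ embeds in $\bar W$. Since $\bar W$ has countable
dimension, $\End_V(\bar W)=\C$. So its monodromy is evaluation at a point $g\in G$.

Suppose now that $M\subset W_1$, where $W_1$ is any $g$-twisted module. Regard
$\cO(G)\otimes W_1$ as a space of maps $\phi:G\to W_1$. It is an equivariant module
under left translations and
\begin{equation}\label{coind}
(Y(a,z)\phi)(k)=Y_{W_1}(k^{-1}a,z)\phi(k).
\end{equation}
Its invariants are the constant maps, and its monodromy is
$(P(f)\phi)(k)=f(kgk^{-1})\phi(k)$. By Prop.~\ref{ff}, $W$ is the submodule
generated by the constants in $M$. So the annihilator of $W$ in $\cO(G)$ is the
ideal of the conjugacy class of $g$. An orbit is determined by its closure.
\end{proof}

\section{Lattice orbifolds}

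From now on $V=V_Q$. Let $\fh=\C\otimes Q\subset V_1$, and let $T$ be the torus of
automorphisms $e^{h_{(0)}}$, $h\in\fh$. By \cite{DN1}, $\Aut V$ is generated by the
$e^{a_{(0)}}$, $a\in V_1$, and the finite group of lifts of isometries of $Q$. It is
an algebraic group, and $a\mapsto a_{(0)}$ identifies its Lie algebra with the
reductive Lie algebra $V_1$, in which $\fh$ is a Cartan subalgebra. We have
$L_1V_1=0$. The group $\Aut V$ permutes the irreducible $V$-modules, which are
labelled by $Q^*/Q$, and its identity component acts trivially on this set.

\subsection{Twisted modules of $V_Q$}

Let $R$ be a commutative algebra and $X\in V_1\otimes R$. Assume either that
$X_{(0)}$ is nilpotent on each $V_h\otimes R$, or that $R=\C$ and $X\in\fh$. Li's
operator (cf. \cite{L2}, \cite{H}) is
\[
\Delta(X,z)=z^{X_{(0)}}\exp\Big(\sum_{n\geq1}\frac{(-1)^{n-1}}{n}z^{-n}X_{(n)}\Big).
\]

\begin{lemma}\label{delta}
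Let $(W,Y_W)$ be a multivalued module on which $R$ acts by endomorphisms. Then
$Y_W^X(a,z)=Y_W(\Delta(X,z)a,z)$ is a multivalued module structure, and
$(Y_W^X)^{-X}=Y_W$. If $g\in\Aut V$ fixes $X$, then $Y_W$ is $g$-twisted if and only
if
\[
Y_W^X(a,e^{2\pi i}z)=Y_W^X(ge^{2\pi iX_{(0)}}a,z)\quad\text{for all }a .
\]
\end{lemma}

\begin{proof}
The $X_{(n)}$, $n\geq0$, commute with each other, and $\Delta(X,z)=e^{\Lambda(z)}$
with $\Lambda(z)=\Res_x\log(z+x)Y(X,x)$. The commutator formula gives
$[\Lambda(z),Y(a,x)]=Y(\Lambda(z+x)a,x)$. Hence
\[
\Delta(X,z)Y(a,x)=Y(\Delta(X,z+x)a,x)\Delta(X,z),\qquad \Delta(X,z)\one=\one .
\]
Since $\Delta$ does not raise weights, $\kappa_\alpha Y^X_W(\alpha,\bz)w\in W\{\bz\}$.
By the last display its diagonal expansion is $Y_W(\Delta(X,z)[\alpha](\bx),z)w$, as
required. The other claims follow from $\Delta(-X,z)=\Delta(X,z)^{-1}$ and
$\Delta(X,e^{2\pi i}z)=\Delta(X,z)e^{2\pi iX_{(0)}}$.
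\end{proof}

\begin{proposition}\label{BK}
Let $g\in\Aut V$ be semisimple. Every $g$-twisted module is a direct sum of
irreducible ones, and there are $|(Q^*/Q)^g|$ of these up to isomorphism. On each of
them $L_0$ is diagonalizable, and for each real $t$ the eigenspaces whose eigenvalue
has real part at most $t$ span a finite dimensional space.
\end{proposition}

\begin{proof}
A semisimple automorphism of $V_1$ preserves a Cartan subalgebra \cite{St}. So after
conjugation $g$ preserves $\fh$ and induces an isometry of $Q$. Let $\sigma$ be the
lift of this isometry used in \cite{BK}. Then $\sigma^{-1}g$ fixes $\fh$ pointwise, so
it acts on the Fock spaces in $V$ by a character of $Q$. Thus
$g=\sigma e^{2\pi ih_{(0)}}$ with $h\in\fh$. Conjugating by $T$, we can remove the
component of $h$ in $(1-\sigma)\fh$, so that $\sigma h=h$. By Lemma~\ref{delta},
$Y_W\mapsto Y_W^h$ is then an equivalence from $\sigma$-twisted to $g$-twisted modules.

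By Th.~4.2 of \cite{BK}, the $\sigma$-twisted modules are completely reducible, and
the irreducible ones are labelled by $(Q^*/Q)^\sigma$. By their construction in
\cite{BK}, each irreducible one is a sum of twisted Fock spaces with finite
multiplicities. The $\fh^\sigma$-weights $\lambda$ of these run over a coset of the
orthogonal projection of $Q$. Passing to $Y_W^h$ replaces $\lambda$ by $\lambda+h$. The
lowest eigenvalue of $L_0$ on the corresponding Fock space is
$\frac12\langle\lambda+h,\lambda+h\rangle$ plus a constant. Its real part tends to
infinity with $\lambda$, since $Q$ is positive definite.
\end{proof}

Let $G\subset\Aut V$ be a closed reductive subgroup, and let $g\in G$ be semisimple.
Its centralizer $Z$ in $G$ is reductive. Let $\fz\subset V_1$ be the Lie algebra of
$Z$, and let $\cN\subset\fz$ be the cone of nilpotent elements. Thus $\cN$ is the zero
set of the invariant homogeneous polynomials of positive degree.

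The group $Z$ permutes the classes of irreducible $g$-twisted modules. The stabilizer
$G_W$ of the class of $W$ has finite index. It therefore contains the identity
component of $Z$, which is generated by divisible groups. So $G_W$ is closed and
reductive, with Lie algebra $\fz$. Put
\[
\tilde G_W=\{(k,u)\in G_W\times GL(W)\mid uY_W(a,z)u^{-1}=Y_W(ka,z)\text{ for all }a\}.
\]
By Schur's lemma this is a central extension of $G_W$ by $\C^\times$.

It is a reductive algebraic group which acts rationally on $W$. To see this, let $W'$
be a nonzero finite sum of eigenspaces of $L_0$. By the density theorem, $\End W'$ is
spanned by compressions of products of modes. Hence $k\mapsto u|_{W'}$ is a morphism
$G_W\to PGL(W')$, and $\tilde G_W$ is the pull-back of $GL(W')$. Enlarging $W'$ does not
change this structure, since a bijective morphism of complex algebraic groups is an
isomorphism.

\begin{definition}\label{R}
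Let $\cR(g,W)$ be the category of $\tilde G_W$-equivariant $\cO(\fz)$-modules $\cF$
such that:

(1) $\tilde G_W$ acts rationally, and $t\in\C^\times$ acts as $t^{-1}$;

(2) $\cF$ is supported on $\cN$, that is, each element is annihilated by a power of
the ideal of $\cN$;

(3) each irreducible representation of $\tilde G_W$ has finite multiplicity in $\cF$.

\noindent Let $X\in\fz\otimes\cO(\fz)$ be the tautological element. We define
\[
\Phi_{g,W}(\cF)=(W\otimes\cF)^{G_W},\qquad\text{with $b\in V^G$ acting by }
Y_W(\Delta(X,z)b,z).
\]
\end{definition}

This makes sense by Lemma~\ref{delta}. Indeed, on each $V_h$ the non-leading
coefficients of the characteristic polynomial of $X_{(0)}$ vanish on $\cN$. So
$X_{(0)}$ is nilpotent modulo any power of the ideal of $\cN$. An irreducible
representation $\delta$ of $\tilde G_W$ which satisfies (1) is an object of
$\cR(g,W)$, with $\fz^*\subset\cO(\fz)$ acting as zero. We write
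\[
M(g,W,\delta)=\Phi_{g,W}(\delta)=\Hom_{\tilde G_W}(\delta^*,W).
\]

\subsection{The modules of $V_Q^G$}\label{last}

The closed conjugacy classes of $G$ are the semisimple ones (cf. \cite{Ri}). So the
maximal ideals of $\cO(G)^G$ correspond to the semisimple classes. Let $\fn$ be the
ideal corresponding to $g$.

\begin{lemma}\label{slice}
The map $(k,x)\mapsto kge^{2\pi ix}k^{-1}$ is a $G$-equivariant isomorphism from the
formal neighbourhood of $G\times^Z\cN$ in $G\times^Z\fz$ onto the formal neighbourhood
of the zero set of $\fn$ in $G$.
\end{lemma}

\begin{proof}
Let $Z$ act on itself by conjugation, and consider $G\times^ZZ\to G$,
$(k,u)\mapsto kguk^{-1}$. This map is \'etale at $(1,1)$, because the Lie algebra of $G$
is the direct sum of $\fz$ and the image of $1-\mathrm{Ad}\,g^{-1}$. It maps the closed
orbit of $(1,1)$ bijectively onto the closed class of $g$. By Luna's fundamental lemma
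\cite{Lu}, on a saturated open neighbourhood of this orbit it is the base change of an
\'etale map between the quotients by $G$. It therefore identifies the formal
neighbourhoods of the corresponding fibres of the two quotient maps. The first fibre is
$G\times^Z\mathcal U$, where $\mathcal U$ is the unipotent variety of $Z$.

Finally, $\exp$ and $\log$ identify the formal neighbourhoods of $\cN$ and $\mathcal U$.
Indeed, in a faithful representation they are given by finite sums on each
infinitesimal thickening.
\end{proof}

\begin{theorem}\label{main}
Let $Q$ be a positive definite even lattice, and let $G\subset\Aut V_Q$ be any closed
reductive subgroup. Let $(g,W)$ run over representatives of the $G$-orbits of pairs
consisting of a semisimple element $g\in G$ and the class of one of the
$|(Q^*/Q)^g|$ irreducible $g$-twisted $V_Q$-modules.

(1) Each $\Phi_{g,W}$ is an exact and fully faithful functor from $\cR(g,W)$ to
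$V_Q^G$-modules. Every $V_Q^G$-module is a direct sum of modules
$\Phi_{g,W}(\cF_{g,W})$. There are no nonzero maps between modules which belong to
different pairs.

(2) The $M(g,W,\delta)$ are irreducible and pairwise inequivalent, and every
irreducible $V_Q^G$-module is isomorphic to one of them.

(3) Extensions between modules which belong to different pairs split, and
\[
\Ext^1\big(M(g,W,\delta),M(g,W,\delta')\big)\cong
\Hom_{\tilde G_W}(\fz^*\otimes\delta,\delta').
\]
\end{theorem}

\begin{proof}
Let $M$ be a $V^G$-module. By Th.~\ref{ind}, $M=\cW^G$ for an equivariant module $\cW$.
Through the monodromy, $\cO(G)^G$ acts on $M$ by endomorphisms, and these preserve the
finite dimensional spaces $M_\mu$. Since $M$ generates $\cW$, the module $\cW$ is a
direct sum of equivariant submodules, on each of which one maximal ideal $\fn$ acts
locally nilpotently. There are no maps between summands with different $\fn$.

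Fix $\fn$ and a corresponding $g$. Let $\mathcal C$ be the category of all equivariant
modules on which $\fn$ is locally nilpotent. We describe $\mathcal C$ by three successive
equivalences.

First, by Lemma~\ref{slice}, an object $\cW$ of $\mathcal C$ is an equivariant
quasi-coherent sheaf on $G\times^Z\fz$ supported on $G\times^Z\cN$. Functions act on it
by $V$-endomorphisms. Restriction to the fibre $\fz$ is an equivalence from such sheaves
to $Z$-equivariant $\cO(\fz)$-modules supported on $\cN$. The restriction $\cW_1$ is a
quotient $V$-module of $\cW$, and it satisfies
\begin{equation}\label{W1}
Y_{\cW_1}(a,e^{2\pi i}z)=Y_{\cW_1}(ge^{2\pi iX_{(0)}}a,z).
\end{equation}
The inverse functor is $\cW_1\mapsto(\cO(G)\otimes\cW_1)^Z$, and on this space the action
of $V$ is given by \eqref{coind}. Conversely, start from any multivalued module $\cW_1$
with compatible actions of $Z$ and $\cO(\fz)$, supported on $\cN$ and satisfying
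\eqref{W1}. Then \eqref{coind} defines an object of $\mathcal C$, with monodromy given by
the map of Lemma~\ref{slice}. So $\mathcal C$ is equivalent to the category of such
$\cW_1$, and $\cW^G=\cW_1^Z$.

Second, $X$ is $Z$-invariant. So by Lemma~\ref{delta}, replacing $Y_{\cW_1}$ by
$Y_{\cW_1}^{-X}$ gives an equivalence with the category of $g$-twisted modules $\cW_2$
with compatible actions of $Z$ and $\cO(\fz)$, supported on $\cN$.

Third, by Prop.~\ref{BK},
\[
\cW_2=\bigoplus_WW\otimes\cF_W,\qquad\cF_W=\Hom_V(W,\cW_2),
\]
and $Z$ permutes the summands. The group $\tilde G_W$ acts on $\cF_W$ by
$(k,u)\phi=k\phi u^{-1}$. This action is rational, since restriction to a nonzero
eigenspace $W_\mu$ embeds $\cF_W$ in $W_\mu^*\otimes\cW_2$. Thus $\cW_2$ is equivalent to a
choice of one $\cF_W$ for each $Z$-orbit, subject to (1) and (2) of Definition~\ref{R}. The
inverse construction is induction of $W\otimes\cF_W$ from $G_W$ to $Z$.

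Under these equivalences, $\cW^G$ is the direct sum over the orbits of the
$\Phi_{g,W}(\cF_W)$. By Prop.~\ref{ff}, $\Phi_{g,W}$ is exact and fully faithful on all
$\cF$ satisfying (1) and (2), and it is bijective on subobjects. Also there are no maps
between different orbits. In particular $M(g,W,\delta)\neq0$, so every $\delta^*$ occurs in
$W$.

It remains to decide when $\Phi_{g,W}(\cF)$ is a module. For the conformal vector $\omega$
we have $\Delta(X,z)\omega=\omega+z^{-1}X+\frac12z^{-2}X_{(1)}X$. Hence $L_0$ acts on
$W\otimes\cF$ as
\[
L_0\otimes1+X_{(0)}+\tfrac12\langle X,X\rangle ,
\]
and the three terms commute. The function $\langle X,X\rangle$ and the non-leading
coefficients of the characteristic polynomial of $X_{(0)}$ on $W_\mu$ are invariant
homogeneous polynomials of positive degree. They vanish on $\cN$, so the last two terms are
locally nilpotent. The generalized eigenspaces of $L_0$ on $\Phi_{g,W}(\cF)$ are therefore
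the spaces $(W_\mu\otimes\cF)^{G_W}$. They vanish when the real part of $\mu$ is sufficiently
negative. As every $\delta^*$ occurs in $W$, they are all finite dimensional exactly when (3)
of Definition~\ref{R} holds. This proves (1).

For (2), we must find the simple objects of $\cR(g,W)$. A simple object $\cF$ is generated by
a finite dimensional representation of $\tilde G_W$, so it is finitely generated over
$\cO(\fz)$. Its support is a nonempty closed invariant subset of $\cN$, and hence contains
$0$. By Nakayama's lemma $\fz^*\cF\neq\cF$. So $\fz^*\cF=0$, and $\cF$ is one of the $\delta$.
Conversely, each $\delta$ is simple.

For (3), the first claim follows from (1). An extension of $\delta$ by $\delta'$ in $\cR(g,W)$
splits as a representation of $\tilde G_W$. The action of $\fz^*$ is then given by an
equivariant map $\fz^*\otimes\delta\to\delta'$, which is independent of the splitting. Every
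such map occurs.
\end{proof}

\begin{corollary}\label{ss}
The modules which belong to $(g,W)$ are all completely reducible if and only if the
centralizer of $g$ in $G$ is finite. In particular, all $V_Q^G$-modules are completely
reducible if and only if $G$ is finite.
\end{corollary}

\begin{proof}
If $\fz=0$, then $\cR(g,W)$ consists of representations of a reductive group. If $\fz\ne0$,
take for $\delta'$ a constituent of $\fz^*\otimes\delta$ in Th.~\ref{main}(3).
\end{proof}

\begin{example}
(1) If $G=\Gamma$ is a finite group of lifts of isometries, the triples $(g,W,\delta)$ are the
labels in the main theorem of \cite{DX}.

(2) Let $Q=A_1$ and $G=PGL_2(\C)$. Then $V_Q^G$ is the Virasoro VOA $L(1,0)$, and the sum of
the two irreducible $V_Q$-modules is $\bigoplus_{j\in\frac12\Z_{\geq0}}\C^{2j+1}\otimes L(1,j^2)$
as a module for $SL_2(\C)$ and $L(1,0)$ (cf. \cite{DG}). Take $g=1$ in Th.~\ref{main}. It
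follows that the modules of finite length with composition factors among the $L(1,j^2)$ form a
category equivalent to that of the finite dimensional rational representations of
$SL_2(\C)\ltimes\mathfrak{sl}_2(\C)^*$.
\end{example}

\begin{remark}\label{sharp}
Th.~\ref{ind} and Cor.~\ref{occurs} are false for arbitrary weak modules, even for lattices.
Let $G=T$, so that $V^G$ is the Heisenberg VOA, and let $0\ne\lambda\in Q$. There is an
irreducible weak $V^G$-module with a vector $w\neq0$ such that $\lambda_{(1)}w=w$, and
$\lambda_{(n)}w=0$ for all other $n\geq0$. Suppose that it lies in a $G$-twisted module. Then
$f(z)=Y(e^\lambda,z)w$ is nonzero by Lemma~\ref{basic}(2). The relation
$L_{-1}e^\lambda=\lambda_{(-1)}e^\lambda$ gives
\[
f'(z)=\Big(z^{-2}+\sum_{n<0}\lambda_{(n)}z^{-n-1}\Big)f(z),
\]
which fails at the lowest power of $z$.

There remains an intermediate case, that of $\Z_{\geq0}$-graded weak modules with infinite
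dimensional homogeneous subspaces. Step 3 of the proof of Prop.~\ref{key} does not apply to
them, and we have not decided whether $V_Q^G$ has irreducible modules of this kind.
\end{remark}

\end{document}
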